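\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\head}[1]{\par\medskip\textbf{#1}}

\title{Scalar Curvature, Systoles of Projective Spaces\\ and Odd Maps to Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The following is shown for all $n\geq2$.

$\bullet_{sys}$ Every Riemannian metric on $\R P^n$ with $Sc\geq n(n-1)$ has a non-contractible loop of length $\leq\pi$, and one of length $<\pi$ unless it is the round metric of curvature one.

$\bullet_{tr}$ More generally, if two metrics $g$ and $\beta$ on $\R P^n$ satisfy $Sc(g)\geq\tr_g\beta$, then $\sys(\beta)\leq\pi\sqrt{n-1}$.

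The inequalities hold on all manifolds which resemble $\R P^n$ in their essential class and their first two Stiefel--Whitney classes. General essential manifolds are not covered.
\end{abstract}

\tableofcontents

\section{Definitions, the Systolic Problem and the Results}

{\it Notation.} Let $X$ be a closed connected manifold of dimension $n\geq2$. Call $X$ {\it projective-like} if it comes with a class $w\in H^1(X;\Z_2)$ such that
$$w^n\neq0,\qquad w_1(X)\in\{0,w\},\qquad w_2(X)\in\{0,w^2\}.$$

{\it Examples.} The space $\R P^n$, all manifolds homotopy equivalent to it, and their connected sums with spin manifolds.

Let $\tilde X\to X$ be the double covering defined by $w$ and let $\sigma$ be its involution. The {\it systole} of a metric $g$ on $X$ is
$$\sys(g)=\min_{x\in\tilde X}dist_g(x,\sigma x).$$
For $X=\R P^n$ this is the length of the shortest non-contractible loop.

Given a function $U$ on $X$, let
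$$\lambda(g,U)=\inf\Big\{\int_X\big(4|du|^2+(Sc(g)-U)u^2\big)\,dvol_g\ :\ \int_Xu^2\,dvol_g=1\Big\}.$$
The inequality $\lambda(g,U)\geq0$ is weaker than $Sc(g)\geq U$. It is the spectral form of a lower bound on the $\mathbb T^\rtimes$-stabilized scalar curvature of [Gr2022].

\head{The Inequalities of Pu and of Bray--Brendle--Eichmair--Neves.}
{\sl If $n=2$ or $n=3$, then the metrics on $\R P^n$ with $Sc\geq n(n-1)$ have $\sys\leq\pi$.}

For $n=2$ this is Pu's inequality [Pu1952] together with the Gauss--Bonnet formula. For $n=3$ it is proved in [BBEN2010] by applying Pu's inequality to a projective plane of least area. We settle the corresponding problem in all dimensions.

\head{1.A. Sharp Systolic Theorem.} {\sl If $X$ is projective-like and $Sc(g)\geq n(n-1)$, then
$$\sys(g)\leq\pi,\leqno{[Sc|sys]_n}$$
with equality only if $(X,g)$ is $\R P^n$ with the metric of constant curvature one.}

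\medskip
The inequality is the case $\beta=(n-1)g$ of the following. Equality is treated in section 6.

\head{1.B. Trace Theorem.} {\sl Let $g$ and $\beta$ be Riemannian metrics on a projective-like $n$-manifold. Then
$$\lambda(g,\tr_g\beta)\geq0\implies\sys(\beta)\leq\pi\sqrt{n-1}.\leqno{[tr|sys]_n}$$}

\head{1.C. Corollary.} {\sl If $X$ is projective-like and $Sc(g)>0$, then some non-contractible loop $\gamma$ satisfies $\int_\gamma\sqrt{Sc}\,ds\leq\pi\sqrt{n(n-1)}$.}

{\it Proof.} Take $\beta=\frac1nSc(g)\cdot g$.

\medskip
{\sc Plan of the Proof.} In [Gr2022], Gromov turns a map from $X$ to a manifold $P$ into a {\it family} of maps from a covering of $X$ to spheres, one for each center $p\in P$, and applies the index theorem for families. As in [Ll1998], the curvature error depends on $\dim X$ and {\it not on $\dim P$}.

In section 2 we apply this idea to a torsion class in $\R P^N$. We find that the scalar curvature cannot dominate $A_n|d\Phi|^2$ for an odd map $\Phi:\tilde X\to S^N$, however large $N$ is. The independence of $N$ is indispensable, since we have no control over the dimensions of the spheres constructed later.

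In sections 3 and 4 we assume that $\sys(\beta)>\pi\sqrt{n-1}$ and that a weighted Ricci curvature is $\geq\beta$ up to a small error in $L^1$. We then construct odd maps with arbitrarily small energy. The sharp constant comes from a second variation of closed loops.

In section 5 we enlarge $g$ in the directions where this Ricci bound fails, and add odd maps whenever it holds. If 1.B were false, this would produce a metric and a map forbidden by section 2.

\subsection{Earlier Work, Borrowed Ideas, Questions}

\textbf{(a)} A bound $\sys\leq const_n$ for essential manifolds with $Sc\geq n(n-1)$ follows from the recent bound on the Urysohn width [OA2026c] and from [Gr1983]. We know of no earlier proof of $[Sc|sys]_n$ for any $n\geq4$. The cases $n=2,3$ are recorded in [CW2026, Proposition 2.4]. For neighbouring sharp results see [KS2026] on $S^1\times\R P^3$ and [CHZ2026] on the stable 2-systole of $\mathbb CP^n$.

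\textbf{(b)} Metrics are enlarged with control of the weighted scalar curvature in [OA2026a], where the trace of the inverse metric bounds the total cost. In [OA2026b] this curvature is made to dominate the energy density of a map to a Hilbert sphere, up to lower order terms. The family index theorem is used in [MWXYZ2026] to show the vanishing of all higher $\hat A$-genera. Our strategy is indebted to these papers. The deformations in [OA2026a,b] are by graphs; ours, in section 5, is different.

\textbf{(c)} Section 5 uses Perelman's first variation formula [Pe2002]. It also uses the principle that the Ricci--DeTurck flow stays regular in a small $C^0$-neighbourhood of a smooth metric [Si2002], [KL2012].

The semigroup inequalities of section 3 are those of Bakry and Ledoux [BGL2014]; for the resulting bound on the Fisher information compare [Ba2020]. Curves of measures are varied by the heat flow with a variable time in [Ku2015] and [La2017]. Measures on curves are used as in [ADS2015] and [AES2016].

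\textbf{(d)} {\sc Question.} Does $[Sc|sys]_n$ hold for all essential manifolds? In the case $w^n\neq0$, only a spin-free version of 2.B is missing, since $w_1$ and $w_2$ play no role elsewhere in the proof.

\section{Odd Maps to Spheres and Families of Dirac Operators}

A smooth map $\Phi:\tilde X\to\R^k$ is {\it odd} if $\Phi\circ\sigma=-\Phi$. Its energy density $|d\Phi|^2$, the squared Hilbert--Schmidt norm, is a function on $X$. Fix one odd map $\Phi_0$ to a unit sphere.

\head{2.A. Two Operations.} (i) {\it Sums.} If $\Phi_j$ are finitely many odd maps to unit spheres, $a_j\geq0$ and $a=\sum a_j>0$, then $\Phi=\bigoplus\sqrt{a_j/a}\,\Phi_j$ is an odd map to a unit sphere, and
$a|d\Phi|^2=\sum a_j|d\Phi_j|^2$.

(ii) {\it Normalization.} Let $\Phi$ be an odd map to $\R^k$, and let $\chi$ be a cutoff equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Divide $(\Phi,\chi(|\Phi|)\Phi_0)$ by its norm, which is $\geq\frac14$. This gives an odd map $\Phi^\natural$ to a unit sphere with
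$$|d\Phi^\natural|^2\leq C|d\Phi|^2+C\,\mathbf 1_{\{|\Phi|\leq1/2\}}|d\Phi_0|^2$$
for an absolute constant $C$.

\head{2.B. Odd Map Inequality.} {\sl Let $X$ be projective-like and $A=400(n+2)$. Then
$$\lambda(g,A|d\Phi|_g^2)\leq0$$
for all metrics $g$, all $N$ and all odd maps $\Phi:\tilde X\to S^N$.}

{\it Proof.} We may assume that $N\geq2n$ and $N\equiv n$ mod $2$. By Wu's formula, $w_1(X)w^{n-1}=Sq^1w^{n-1}=(n-1)w^n$. Hence $w_1(X)=(n-1)w$.

{\it The family.} If $n$ is odd, let $k=1$ and let $\sigma$ act trivially on $\R^k$. If $n$ is even, let $k=2$ and let $\sigma$ act by $diag(1,-1)$. For large $R$ put
$$Y=\tilde X\times\R^k/R\Z^k,\qquad P=\R P^N\times\R^2/\Z^2,\qquad \mathcal Y=(Y\times S^N\times\R^2/\Z^2)/\sigma,$$
where $\sigma$ is antipodal on $S^N$ and trivial on the last factor. Then $\mathcal Y\to P$ is a bundle with the even dimensional fiber $Y$.

Let $L$ be the real line bundle on $X$ defined by $w$. The vertical tangent bundle is induced from $TX\oplus\R$ for odd $n$, and from $TX\oplus\R\oplus L$ for even $n$. It is orientable and has $w_2\in\{0,w^2\}$. So it has a $spin^c$ structure whose determinant line, trivial or induced from $L\otimes\mathbb C$, is flat.

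{\it Maps to spheres.} Write the points of $Y\times S^N\times\R^2/\Z^2$ as $(x,z,p,r_1,r_2)$ with $|z_i|\leq R/2$ and $|r_i|\leq1/2$, and let
$$F=\big(\Phi(x)-(1+r_1)p,\ z/R,\ r_2\big)\in\mathbf V=\R^{N+1}\oplus\R^k\oplus\R.$$
This map is equivariant, and $|F|\geq\frac12$ wherever the coordinates are ambiguous. Both eigenspaces of $\sigma$ in $\mathbf V$ have even dimensions, so $\mathbf V$ is a complex representation.

Let $c$ be the self-adjoint Clifford action of $\mathbf V\oplus\R$ on $\Lambda^\ast_{\mathbb C}\mathbf V$, where the last basis vector acts as the grading. Let $\iota$ be a smooth radial $20$-Lipschitz map of degree one from $\mathbf V$ to the unit sphere in $\mathbf V\oplus\R$, which sends $\{|v|\geq\frac14\}$ to the north pole. The projection
$$e=\tfrac12\big(1+c(\iota\circ F)\big)$$
defines a vector bundle on $\mathcal Y$. Its value $e_\infty$ at the north pole defines another one, which is trivial on the fibers. The difference $[e]-[e_\infty]$ is, up to sign, the $F$-pullback of the Thom class of $\mathbf V$.

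{\it The index is non-zero.} The zero set of $F$ in $\mathcal Y$ is cut out transversally and is a copy of $X$. It projects to $P$ by $j=([\Phi],0,0)$. By the index theorem for families [AS1971], the fiberwise Dirac operator twisted with $[e]-[e_\infty]$ has index $\pm j_!(1)\in K^0(P)$.

After a homotopy $j$ is an embedding, and $j_!(1)$ is the image of the Thom class of its $spin^c$ normal bundle. The leading term of this class in the Atiyah--Hirzebruch spectral sequence lies in $H^{N+2-n}(P;\Z)$ and reduces mod $2$ to the Poincar\'e dual of $j_\ast[X]$. It is non-zero, because $w^n\neq0$.

The spectral sequence degenerates. Indeed, its differentials have odd degrees and torsion values, while $H^\ast(\R P^N;\Z)$ is concentrated in even degrees, apart from a possible $\Z$ in the top degree. And $P_+$ is stably a wedge of suspensions of $\R P^N_+$. Thus $j_!(1)\neq0$.

{\it The curvature estimate.} Since $\|c(v)\|=|v|$ in all dimensions, we have $\|de(\xi)\|\leq10|dF(\xi)|$. Hence the curvature $e\,de\wedge de$ on a pair of vectors $\xi,\xi'$ has norm $\leq200|dF(\xi)||dF(\xi')|$. So the twisting term in the Lichnerowicz formula on a fiber is bounded by
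$$100(n+2)\big(|d\Phi|^2+2R^{-2}\big).$$
By Kato's inequality, the operators twisted with $e$ and with $e_\infty$ satisfy
$$4D^2\geq\lambda(g,A|d\Phi|^2)-2AR^{-2}.$$
If $\lambda(g,A|d\Phi|^2)$ were positive, they would all be invertible for large $R$, and the index would vanish. QED.

\section{Gradient Estimates under an Integral Ricci Bound}

Fix a metric $\beta$ on $X$ and $\kappa>0$. For a metric $g$ and a probability measure $m=e^{-f}dvol_g$, let $Ric_f=Ric+\nabla^2f$. Let $W=W(g,m)\geq0$ be the smallest function such that
$$Ric_f\geq\beta-Wg.$$
In this section and in the next one we consider a sequence of smooth pairs $(g_i,m_i)$ with
$$g_i\geq\kappa\beta,\qquad\int W(g_i,m_i)\,dm_i\to0.\leqno{[Ric]_{L^1}}$$

We lift everything to $\tilde X$, normalize the measures to mass one and mostly omit the index $i$. Integrals, $\dv$ and $\Delta=\dv\nabla$ refer to $m$. The resolvents
$$R_\varepsilon=(1-\varepsilon\Delta)^{-1}$$
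are symmetric, preserve positivity and constants, and are contractions in all $L^p$. We write $o(1)$ for sequences which tend to zero in $L^1(m_i)$.

Call a sequence of smooth functions $u=(u_i)$ {\it tame} if $|u|\leq C$ and $|\nabla u|^2\leq C^2+o(1)$ for some $C$. A fixed smooth function on $\tilde X$ is tame, and so are polynomials in tame sequences.

\head{3.A. Resolvent Lemma.} {\sl Let $u$ be tame, let $\varepsilon>0$ be fixed and let $z=R_\varepsilon u$. Then
$$|\nabla z|^2+2\varepsilon R_\varepsilon\big(\beta(\nabla z,\nabla z)\big)\leq R_\varepsilon|\nabla u|^2+o(1),\qquad|\nabla z|\leq R_\varepsilon|\nabla u|+o(1).$$
In particular, $z$ is tame.}

{\it Proof.} By scaling, let $\varepsilon=C=1$. Since $W$ is small only in $L^1$, we may use the Bochner formula only for essentially bounded vector fields. So we first solve a non-linear equation.

Choose $\theta=\theta_i\in(0,1)$ with $\theta\sup W\to0$. Take a smooth function $a$ with $a(s)=s$ on $[0,6]$, $\theta\leq a'\leq1$ and $a(s)\leq7+\theta s$. Let $v$ solve
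$$v-\dv\xi=u,\qquad\xi=a(|\nabla v|)\frac{\nabla v}{|\nabla v|}.$$
This is the uniformly elliptic Euler equation of a convex functional, so it has a smooth solution. We have $|v|\leq1$ and $\theta\int|\nabla v|^2\leq\int\la\xi,\nabla v\ra\leq1$. Therefore $\int W|\xi|^2\to0$.

{\it The set where $\nabla v$ is large has small capacity.} In the Bochner identity
$$\dv(\nabla_\xi\xi)=\la\xi,\nabla\dv\xi\ra+\tr(\nabla\xi\circ\nabla\xi)+Ric_f(\xi,\xi)$$
the trace is non-negative, since $\nabla\xi$ is the product of a positive symmetric operator with $\nabla^2v$. Put $q=|\nabla v|^2$. Multiply the identity by $\varphi(q)$, where $\varphi=0$ on $[0,4]$, $\varphi'>0$ on $(4,36)$ and $\varphi=1$ on $[36,\infty)$. Where $\varphi'\neq0$, we have $\nabla_\xi\xi=\frac12\nabla q$. Hence
$$\tfrac12\int\varphi'(q)|\nabla q|^2+\int\varphi(q)\la\xi,\nabla v-\nabla u\ra\leq\int W|\xi|^2.$$
For $q\geq4$ we have $\la\xi,\nabla v-\nabla u\ra\geq\frac14|\xi|^2-(|\nabla u|-1)_+^2$, and the last term is $o(1)$. It follows that
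$$m\{q\geq9\}\to0,\qquad\int_{\{9\leq q\leq25\}}|\nabla q|^2\to0.\leqno{[cap]}$$
Let $\chi=\chi(q)$ be a cutoff equal to $1$ for $q\leq9$ and to $0$ for $q\geq25$. Then $1-\chi$ and $\nabla\chi$ tend to zero in $L^2$.

{\it Comparison with $z$.} On $\{q<36\}$ the difference $d=v-z$ satisfies $\Delta d=d$. Testing with $\chi^2d$ gives $\int|\nabla(\chi d)|^2\leq\int d^2|\nabla\chi|^2\to0$. Testing the equation for $z$ with $(1-\chi)^2z$ gives
$$\int|\nabla((1-\chi)z)|^2=\int z^2|\nabla\chi|^2+\int(1-\chi)^2z(u-z)\to0.$$
So $\chi\nabla v-\nabla z\to0$ in $L^2$.

{\it Conclusion.} On $\{q<36\}$ the usual Bochner formula gives
$$\tfrac12\Delta q\geq q-\la\nabla u,\nabla v\ra+\beta(\nabla v,\nabla v)-Wq.$$
Let $G(q)=\int_0^q\chi$. The terms $G-\chi q$, $\chi'|\nabla q|^2$ and $\chi Wq$ are $o(1)$, so on all of $\tilde X$
$$(1-\Delta)G(q)\leq|\nabla u|^2-2\chi\beta(\nabla v,\nabla v)+o(1).$$
Also $G(q)=|\nabla z|^2+o(1)$ and $\chi\beta(\nabla v,\nabla v)=\beta(\nabla z,\nabla z)+o(1)$. Applying $R_1$ proves the first inequality.

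By Kato's inequality, $\Delta|\nabla v|\geq|\nabla v|-|\nabla u|-W|\nabla v|$ weakly on $\{q<36\}$. The same argument with $\int_0^{|\nabla v|}\chi(s^2)ds$ in place of $G(q)$ proves the second one. QED.

\medskip
Fix a countable $\sigma$-invariant set $\Psi=-\Psi$ of smooth functions on $\tilde X$ with $|d\psi|_\beta\leq1$, such that
$$dist_\beta(x,y)=\sup_{\psi\in\Psi}\big(\psi(x)-\psi(y)\big).$$

\head{3.B. The Limit Space.} {\sl There exist a compact set $\Omega\subset\ell^2$ invariant under an involution $\sigma$ which permutes the coordinates, a continuous equivariant map $\Omega\to\tilde X$, an invariant probability measure $m$ on $\Omega$, and a symmetric Markov semigroup $P_t=e^{t\Delta}$ on $L^2(m)$ commuting with $\sigma$, with the following properties.

{\rm(i)} The Dirichlet form of $P_t$, with domain $\mathcal D$, equals $\int|\nabla u|^2dm$ for a linear map $\nabla:\mathcal D\to L^2(m;\R^n)$ which obeys the chain rule. The coordinates $x_j$ lie in $\mathcal D$, they satisfy $\sum|\nabla x_j|^2\leq1$, and polynomials in them are dense in $\mathcal D$. Each $\psi\in\Psi$, regarded as a function on $\Omega$, is a multiple of a coordinate.

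{\rm(ii)} For $u\in\mathcal D$ and $\psi\in\Psi$,
$$|\nabla P_tu|\leq P_t|\nabla u|,\leqno{[\nabla]_1}$$
$$|\nabla P_tu|^2+2\int_0^tP_r\big(\la\nabla\psi,\nabla P_{t-r}u\ra^2\big)dr\leq P_t|\nabla u|^2.\leqno{[\nabla]_2}$$

{\rm(iii)} Given an odd $\Phi\in\mathcal D^k$ and $\epsilon>0$, there are arbitrarily large $i$ and odd maps $\Phi_i:\tilde X\to\R^k$ with
$$\int|d\Phi_i|^2_{g_i}dm_i\leq\int|\nabla\Phi|^2dm+\epsilon,\qquad m_i\{|\Phi_i|\leq\tfrac12\}\leq m\{|\Phi|\leq1\}+\epsilon.$$}

{\it Proof.} Take the ultraproduct (Loeb) probability space of the $(\tilde X,m_i)$. A sequence of functions which is uniformly bounded up to $o(1)$ has a bounded limit there, and limits commute with algebraic operations and with integration. The $R_\varepsilon$ act on these limits as symmetric Markov operators.

Let $\mathcal A$ be the smallest unital $\mathbb Q$-algebra of sequences which contains all $R_\varepsilon\psi$ and is stable under all $R_\varepsilon$, for rational $\varepsilon$. It is countable and $\sigma$-invariant. By 3.A and the Leibniz rule, its members are tame and their Laplacians are bounded up to $o(1)$.

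Let $\mathcal F$ be the sigma-algebra generated by the limits of the members of $\mathcal A$, and let $H=L^2(\mathcal F)$. These limits are dense in $H$. For tame $u$ we have $\|R_\varepsilon u-u\|_2^2\leq\varepsilon\|\nabla u\|_2^2$. Hence $\Psi\subset H$, and the $R_\varepsilon$ restrict to the resolvent of a strongly continuous symmetric Markov semigroup $P_t$ on $H$. By symmetry, they commute with the conditional expectation on $\mathcal F$.

{\it Measurability of the gradients.} Put $\Gamma(u,u')=\lim\la\nabla u_i,\nabla u_i'\ra$ and $\Gamma(u)=\Gamma(u,u)$. We claim that $\lim\Delta u_i$ and $\Gamma(u)$ lie in $H$ for all $u\in\mathcal A$.

Suppose that $\lim\Delta u_i\in H$. Then
$$2R_\varepsilon\Gamma(u)=\varepsilon^{-1}(R_\varepsilon u^2-u^2)-2R_\varepsilon(u\lim\Delta u_i)\in H.$$
Integration by parts gives $\int\Gamma(u-R_\varepsilon u)=O(\varepsilon)$, so $\Gamma(R_\varepsilon u)\to\Gamma(u)$ in $L^1$. By 3.A we have $\Gamma(R_\varepsilon u)\leq R_\varepsilon\Gamma(u)$, and the right hand side has the same integral as $\Gamma(u)$. Hence $R_\varepsilon\Gamma(u)\to\Gamma(u)$ in $L^1$, and so $\Gamma(u)\in H$.

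By polarization, the sequences in $\mathcal A$ with $\lim\Delta u_i\in H$ form a subalgebra. It contains all $R_\varepsilon u$ with $u\in\mathcal A\cup\Psi$, and the claim follows.

{\it Proof of} (i) {\it and} (iii). By the claim, the limits of $\mathcal A$ lie in the domain of the generator, and the Dirichlet form on them is $\int\Gamma(u)$. They are dense in $\mathcal D$, being dense in $H$ and stable under $R_\varepsilon$. The Gram matrices $\Gamma(u,u')$ have ranks $\leq n$. So the Gram--Schmidt process gives $\mathcal F$-measurable vectors $\nabla u\in\R^n$ with $\la\nabla u,\nabla u'\ra=\Gamma(u,u')$. This $\nabla$ obeys the Leibniz rule, hence the chain rule, and extends to $\mathcal D$ by continuity. Each $\psi=\lim_{\varepsilon\to0}R_\varepsilon\psi$ lies in $\mathcal D$ and has bounded gradient, by 3.A.

Multiply the members of $\mathcal A\cup\Psi$ by rapidly decreasing positive constants, the same for $u$ and for $u\circ\sigma$, and use them as the coordinates of a map to a compact subset of $\ell^2$. Let $m$ be the image measure and $\Omega$ its support. The $\Psi$-coordinates of a point of $\Omega$ are those of a unique point of $\tilde X$, which defines the map $\Omega\to\tilde X$. This proves (i). For (iii), approximate the components of $\Phi$ in $\mathcal D$ by odd members of $\mathcal A$.

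{\it Proof of} (ii). For $u,\varphi\in\mathcal A$, the identity
$$\int\varphi\la\nabla\psi,\nabla u\ra=-\int\psi\big(\varphi\Delta u+\la\nabla\varphi,\nabla u\ra\big)$$
holds on $\Omega$ as well as for each $i$. So $\la\nabla\psi,\nabla u\ra$ is the conditional expectation of $\lim\la\nabla\psi,\nabla u_i\ra$. Since $\la\nabla\psi,\nabla u_i\ra^2\leq\beta(\nabla u_i,\nabla u_i)$, Jensen's inequality and 3.A yield
$$|\nabla R_\varepsilon u|^2+2\varepsilon R_\varepsilon\big(\la\nabla\psi,\nabla R_\varepsilon u\ra^2\big)\leq R_\varepsilon|\nabla u|^2,\qquad|\nabla R_\varepsilon u|\leq R_\varepsilon|\nabla u|.$$
These extend to $u\in\mathcal D$ by density. Iterate them and use the convergence $R_{t/k}^ku\to P_tu$ in $\mathcal D$. QED.

\medskip
{\sc Kernels.} Let $m_t(dx,dy)=m(dx)p_t(x,dy)$ be the symmetric measure on $\Omega\times\Omega$ which represents $P_t$. By strong continuity,
$$\int|\varphi(x)-\varphi(y)|^2dm_t\to0\quad\mbox{ for }t\to0\mbox{ and all }\varphi\in L^2(m).\leqno{[x\approx y]}$$
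Write $\|\cdot\|_{t,x}$ for the norm in $L^2(p_t(x,\cdot))$. Let $T_x\subset\R^n$ be the span of the vectors $\nabla x_j(x)$. Statements about kernels are meant for almost all $t$ and almost all points.

\head{3.C. Representation Lemma.} {\sl There are vectors $S_t(x,y)\in\R^n$ and $n\times n$ matrices $M_t(x,y)$, jointly measurable in $(t,x,y)$, such that, for $\varphi\in L^2(m)$, $u\in\mathcal D$ and $v\in\R^n$,
$$\nabla P_t\varphi(y)=-\int\varphi(x)S_t(x,y)\,p_t(y,dx),$$
$$\Delta P_tu(x)=\int\la\nabla u(y),S_t(x,y)\ra\,p_t(x,dy),$$
$$\la\nabla P_tu(x),v\ra=\int\la\nabla u(y),M_t(x,y)v\ra\,p_t(x,dy).$$
They have the following properties.

$\bullet_S$ \ $2t\int S_t\otimes S_t\,p_t(y,dx)\leq Id$ \ and \ $t^2\int|S_t|^4dm_t\leq C_n$.

$\bullet_M$ \ $\|M_tv\|_{t,x}\leq|v|$. Moreover, $\sup\{\|M_tv-v\|_{t,x}:v\in T_x,\ |v|\leq1\}\to0$ in measure for $t\to0$.

$\bullet_\psi$ \ For each $\psi\in\Psi$ there are functions $\epsilon_t$, uniformly bounded for $t\leq1$ and tending to zero in $L^1$, such that, for all $v$,
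$$\|M_tv\|_{t,x}^2\leq|v|^2-2t\la\nabla\psi(x),v\ra^2+t\epsilon_t(x)|v|^2.$$}

{\it Proof.} Let $\varphi$ be bounded with positive infimum, let $1<p\leq2$ and put $\varphi_r=P_{t-r}\varphi$. By the Cauchy--Schwarz and Jensen inequalities and $[\nabla]_1$,
\begin{align*}
P_t\varphi^p-(P_t\varphi)^p&=p(p-1)\int_0^tP_r\big(\varphi_r^{p-2}|\nabla\varphi_r|^2\big)dr\\
&\geq p(p-1)\,t\,(P_t\varphi)^{p-2}|\nabla P_t\varphi|^2.
\end{align*}
Take $p=2$ and add constants to $\varphi$; then take $p=4/3$ and split $\varphi$ into its positive and negative parts. We get, for all $\varphi$,
$$2t|\nabla P_t\varphi|^2\leq P_t\varphi^2,\qquad\sqrt t\,|\nabla P_t\varphi|\leq C\big(P_t|\varphi|^{4/3}\big)^{3/4}.$$
The Riesz theorem, applied at almost every $y$ to a countable dense set of $\varphi$, gives $S_t$ and $\bullet_S$. The formula for $\Delta P_tu$ follows from $\int\varphi\Delta P_tu=-\int\la\nabla P_t\varphi,\nabla u\ra$.

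By $[\nabla]_2$, the functional $\nabla u\mapsto\la\nabla P_tu(x),v\ra$, defined on the gradients of rational polynomials, has norm $\leq|v|$ with respect to $\|\cdot\|_{t,x}$. Let $M_tv$ be its Riesz representative in the closed span of these gradients. Both constructions are measurable, by Gram--Schmidt. Next,
$$\int|M_t\nabla u(x)-\nabla u(y)|^2dm_t\leq2\int\big(|\nabla u|^2-\la\nabla u,\nabla P_tu\ra\big)dm\to0.$$
With $[x\approx y]$ and linearity, this proves $\bullet_M$.

Finally, the quadratic form $D_r(u)=P_r|\nabla u|^2-|\nabla P_ru|^2$ is pointwise non-negative. Let $N=P_t|\nabla u|^2$, so that $D_r(P_{t-r}u)\leq N$. The Cauchy--Schwarz inequality for $D_r$ gives
$$\big|P_r\la\nabla\psi,\nabla P_{t-r}u\ra-\la\nabla\psi,\nabla P_tu\ra\big|\leq\big(D_r(\psi)^{1/2}+|\nabla P_r\psi-\nabla\psi|\big)N^{1/2}.$$
The first factor on the right is bounded, does not depend on $u$, and tends to zero in $L^1$ for $r\to0$. Insert this in $[\nabla]_2$ and use $P_r(\varphi^2)\geq(P_r\varphi)^2$:
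$$|\nabla P_tu|^2+2t\la\nabla\psi,\nabla P_tu\ra^2\leq(1+t\epsilon_t)N.$$
The form dual to $|\cdot|^2+2t\la\nabla\psi,\cdot\ra^2$ is $|v|^2-2t\la\nabla\psi,v\ra^2/(1+2t|\nabla\psi|^2)$, and $\bullet_\psi$ follows. QED.

\section{Extremal Length and the Second Variation of Loops}

{\it Notation and Definitions.} Let $E(x):\R^n\to\ell^2$ be the map $v\mapsto(\la\nabla x_j(x),v\ra)_j$. It has norm $\leq1$. The {\it velocity} $v(s)\in T_{\gamma(s)}$ of an absolutely continuous curve $\gamma$ in $\Omega$ is the shortest vector with $E(\gamma)v=\dot\gamma$. We put $|v|=\infty$ if there is none.

A {\it plan} is a probability measure $\Pi$ on such curves, taken up to reparametrization, for which there is a {\it length density} $\rho_\Pi\in L^2(m)$ with
$$\int\!\!\int\varphi(\gamma)|v|\,ds\,d\Pi=\int\varphi\rho_\Pi\,dm\quad\mbox{ for all Borel }\varphi\geq0.$$
A plan is {\it closed} if almost every curve ends at the $\sigma$-image of its starting point.

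We use the following case of the superposition principle in $\R^\infty$ [AT2014, Theorem 7.1], applied to the vector field $E(J_s/\rho_s)$.

\head{Superposition.} {\sl Let $\rho_sm$ be a weakly continuous path of probability measures on $\Omega$. Let $J_s:\Omega\to\R^n$ vanish where $\rho_s$ does, let $\int\!\!\int|J_s|\,dm\,ds<\infty$, and let
$$\frac d{ds}\int u\rho_s\,dm=\int\la\nabla u,J_s\ra\,dm$$
for all smooth functions $u$ of finitely many coordinates. Then there is a probability measure on absolutely continuous curves with time marginals $\rho_sm$ and with length density $\leq\int|J_s|\,ds$.}

\head{4.A. Compactness Lemma.} {\sl Let $\Pi_k$ be plans whose length densities converge weakly in $L^2$ to $\rho$. Then a subsequence converges weakly to a plan $\Pi$ with $\rho_\Pi\leq\rho$.}

{\it Proof.} Parametrize the curves on $[0,1]$ with constant $\ell^2$-speed. Their expected $\ell^2$-lengths are bounded, so the $\Pi_k$ are tight; let $\Pi$ be a limit. By semicontinuity, the $\ell^2$-length measure of $\Pi$ is $\leq\rho m$.

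The norms $N_j(x,\xi)=\min_v\big(|v|+j\|\xi-E(x)v\|\big)$ lie between $\|\xi\|$ and $j\|\xi\|$, and $N_j(\gamma,\dot\gamma)$ increases to $|v|$ for $j\to\infty$. By Lusin's theorem, $E$ agrees with a continuous field $E'$ of norm $\leq1$ outside a set of arbitrarily small measure $\epsilon$. Let $N_j'$ be defined with $E'$.

For continuous $\varphi>0$ the functional $\int\varphi(\gamma)N_j'(\gamma,\dot\gamma)ds$ is lower semicontinuous. Replacing $N_j'$ by $N_j$ changes its mean under $\Pi_k$, or under $\Pi$, by $O(j\sqrt\epsilon)$, uniformly in $k$. Hence $\int\!\!\int\varphi N_j\,ds\,d\Pi\leq\int\varphi\rho\,dm$. Let $j\to\infty$. QED.

\medskip
The next statement is the source of the sharp constant.

\head{4.B. Loop Inequality.} {\sl If $\Omega$ carries a closed plan, then $\sys(\beta)\leq\pi\sqrt{n-1}$.}

{\it Proof. The extremal plan.} By 4.A there is a closed plan $\Pi$ whose length density $\omega=\rho_\Pi$ has the least $L^2$-norm. By convexity we may take $\Pi$ to be $\sigma$-invariant, and
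$$\int\omega\rho_{\Pi'}\,dm\geq\Lambda:=\int\omega^2dm\quad\mbox{ for all closed plans }\Pi'.\leqno{[extr]}$$
Applied to the normalized restrictions of $\Pi$, this shows that $\int\omega(\gamma)|v|\,ds=\Lambda$ for almost every $\gamma$.

Reparametrize the curves so that $|v|=\omega(\gamma)$. Let $T=T(\gamma)$ be the total time, and extend $\gamma$ by $\gamma(s+T)=\sigma\gamma(s)$. Let $\mu=ds\,d\Pi$ be the measure on the pairs $(\gamma,s)$ with $0\leq s<T$. Under $\mu$, the point $x=\gamma(s)$ has the distribution $\mathbf 1_{\{\omega>0\}}m$. In particular $T<\infty$ almost surely, and
$$\int|v|^2d\mu=\Lambda,\qquad\int P_\tau(\omega^2)(x)\,d\mu\leq\Lambda\ \mbox{ for all }\tau.\leqno{[\mu]}$$
By the Cauchy--Schwarz inequality, $T\Lambda\geq\|\gamma(0)-\sigma\gamma(0)\|^2$. Since $\sigma$ acts freely on the compact set $\Omega$, we have $T\geq T_0>0$.

{\it The variation.} Choose $\gamma$ according to $\Pi$ and a base point $a\in[0,T]$ uniformly. For each $\theta\in[0,1]$, the position $x$ and the velocity $v$ at the time $a+\theta T$ have, jointly with $T$, the distribution given by $T^{-1}\mu$. Replace $x$ by a random point $y$ with the distribution $p_\tau(x,\cdot)$, where
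$$\tau=\tau(\theta)=t\sin^2\pi\theta$$
and $t>0$ is small. Put
$$V_\theta=M_\tau(x,y)v+\frac{\tau'(\theta)}TS_\tau(x,y),\qquad d\mu_\tau=d\mu\;p_\tau(x,dy).$$
We claim that
$$\Lambda\leq\int_0^1\!\!\int\omega(y)|V_\theta|\,d\mu_\tau\,d\theta.\leqno{[var]}$$

To see this, partition $\Omega$ into finitely many small Borel cells $Z$. Let $\rho^Z_\theta\leq1/T_0$ be the density of $x$ on the event $\{\gamma(a)\in Z\}$. It satisfies a continuity equation in $\theta$ with a current bounded by $\omega$. By density, this equation may be tested with all $u\in\mathcal D$. So 3.C gives, for $0<\theta<1$,
\begin{align*}
\frac d{d\theta}\int u\,P_\tau\rho_\theta^Z\,dm&=\mathbb E\big[T\la\nabla P_\tau u(x),v\ra+\tau'\Delta P_\tau u(x);\ \gamma(a)\in Z\big]\\
&=\mathbb E\big[T\la\nabla u(y),V_\theta\ra;\ \gamma(a)\in Z\big].
\end{align*}
Apply superposition to each path $P_\tau\rho^Z_\theta$ and add the resulting measures. Since $\tau(0)=\tau(1)=0$, each of the curves obtained starts in some $Z$ and ends in $\sigma Z$.

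The length density of these curves is at most $\rho'=\int_0^1\rho'_\theta\,d\theta$, where $\rho'_\theta m$ is the distribution of $y$ under $|V_\theta|\mu_\tau$. The distribution of $y$ under $\mu_\tau$ is $\leq m$. Hence $\|\rho'_\theta\|_2^2\leq\int|V_\theta|^2d\mu_\tau$, which is bounded by $\bullet_S$ and $\bullet_M$, since $\tau'^2/\tau$ is bounded. The function $\rho'$ does not depend on the partition. Let the cells shrink. Then 4.A gives a {\it closed} plan with length density $\leq\rho'$, and $[extr]$ implies $[var]$.

{\it Pairing $\theta$ with $1-\theta$.} These two values have the same $\tau$ and opposite $\tau'$. Write $V^\pm$ for the two vectors, and let $e=2M_\tau v/(|V^+|+|V^-|)$, with $e=0$ if both vanish. Then $|e|\leq1$. The parallelogram law gives
$$\Big(\frac{|V^+|+|V^-|}2\Big)^2=|M_\tau v|^2+\frac{\tau'^2}{T^2}\big(|S_\tau|^2-\la S_\tau,e\ra^2\big).$$
So $[var]$, the inequality $2ab\leq a^2+b^2$ and the second part of $[\mu]$ imply
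$$\Lambda\leq\int_0^1\!\!\int\Big(|M_\tau v|^2+\frac{\tau'^2}{T^2}\big(|S_\tau|^2-\la S_\tau,e\ra^2\big)\Big)d\mu_\tau\,d\theta.\leqno{[var]_2}$$
We estimate the two terms for $t\to0$.

{\it The first term.} For a finite set $\Psi'\subset\Psi$ let $|v|_{\Psi'}=\max_{\psi\in\Psi'}|\la\nabla\psi,v\ra|$. We have $\int_0^12\tau\,d\theta=t$ and $|v|^2=\omega^2\in L^1$. So, by $\bullet_\psi$ and $[\mu]$, the first term is at most
$$\Lambda-t\int|v|^2_{\Psi'}\,d\mu+o(t).$$

{\it The second term.} Fix $\theta$. By $\bullet_M$ and $\bullet_S$, both $M_\tau v-v$ and $\tau'S_\tau/T$ tend to zero in $L^2(\mu_\tau)$. Hence $e-\nu\to0$ in measure, where $\nu=v/|v|$. By the $L^4$-bound in $\bullet_S$, the functions $\tau|S_\tau|^2$ are uniformly integrable, so $e$ may be replaced by $\nu$ with an error $o(1/\tau)$.

Let $Q(x)m(dx)$ be the image of the matrix valued measure $T^{-2}(Id-\nu\otimes\nu)\mu$ under $(\gamma,s)\mapsto x$. The field $Q$ is bounded, non-negative and independent of $t$. By $[x\approx y]$ and $\bullet_S$,
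\begin{align*}
2\tau\int T^{-2}\big(|S_\tau|^2-\la S_\tau,\nu\ra^2\big)d\mu_\tau&=2\tau\int\la Q(x)S_\tau,S_\tau\ra\,dm_\tau\\
&=2\tau\int\la Q(y)S_\tau,S_\tau\ra\,dm_\tau+o(1)\\
&\leq\int\tr Q\,dm+o(1)=(n-1)\int T^{-2}d\mu+o(1).
\end{align*}
Now $\tau'^2/2\tau=2\pi^2t\cos^2\pi\theta$ has integral $\pi^2t$. By dominated convergence in $\theta$, the second term is at most $(n-1)\pi^2t\int T^{-2}d\mu+o(t)$.

{\it Conclusion.} Insert both estimates in $[var]_2$, cancel $\Lambda$, divide by $t$ and let $t\to0$. Then let $\Psi'$ increase to $\Psi$. We obtain
$$\int\Big(\int_0^T|v|_\Psi^2\,ds\Big)d\Pi\leq(n-1)\pi^2\int T^{-1}d\Pi.$$
The image of $\gamma$ in $\tilde X$ joins a point to its $\sigma$-image, so $\int_0^T|v|_\Psi\,ds\geq\sys(\beta)$. Hence the inner integral on the left is $\geq\sys(\beta)^2/T$. QED.

\head{4.C. Small Energy Theorem.} {\sl Let $\sys(\beta)>\pi\sqrt{n-1}$ and $\kappa,\eta>0$. Then there is $\delta>0$ with the following property. If $g\geq\kappa\beta$ and $\int W(g,m)\,dm\leq\delta$, then there is an odd map $\Phi$ from $\tilde X$ to a unit sphere with
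$$\int|d\Phi|_g^2\,dm\leq\eta.$$}

{\it Proof.} Otherwise there is a sequence of counterexamples which satisfies $[Ric]_{L^1}$. By 4.B, its limit $\Omega$ carries no closed plan.

Fix $t>0$. For a finite $\sigma$-invariant Borel partition $\{Z\}$ of $\Omega$, put
$$K_Z=P_t\mathbf 1_Z,\qquad O=\sum_Z\int\min(K_Z,K_{\sigma Z})\,dm.$$
We claim that the overlap $O$ tends to zero with the diameters of the cells.

By $\bullet_S$, we have $\sum_Z|\nabla P_s\mathbf 1_Z|\leq\sqrt{n/2s}$. So superposition, applied to the paths $P_s\mathbf 1_Z$, $0\leq s\leq t$, gives curves which start in $Z$ and whose ends have the density $K_Z$. Their total length density is $\leq\sqrt{2nt}$.

Restrict the families for $Z$ and for $\sigma Z$ so that their ends have the common density $\min(K_Z,K_{\sigma Z})$, and glue them at these ends. After summing over $Z$ and dividing by $O$, we get a plan of curves going from cells $Z$ to $\sigma Z$, with length density $\leq2\sqrt{2nt}/O$. If $O$ did not tend to zero, 4.A would give a closed plan. This proves the claim.

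For small $\epsilon>0$ consider the odd map with the components
$$\Phi_Z=\sqrt{K_Z+\epsilon}-\sqrt{K_{\sigma Z}+\epsilon}.$$
By 3.C and the Cauchy--Schwarz inequality,
$$|\nabla\Phi|^2\leq\sum_Z\frac{|\nabla K_Z|^2}{K_Z+\epsilon}\leq\frac n{2t}.$$
Also $|\Phi|^2\leq2$, and for $\epsilon\to0$
$$\int(2-|\Phi|^2)\,dm\to2\sum_Z\int\sqrt{K_ZK_{\sigma Z}}\,dm\leq2\sqrt{2O}.$$
Choose $t$ large, then the cells small, and then $\epsilon$ small. This makes both $\int|\nabla\Phi|^2$ and $m\{|\Phi|\leq1\}$ as small as we wish. Transfer $\Phi$ to $(\tilde X,g_i,m_i)$ by 3.B(iii) and normalize it by 2.A(ii). Since $|d\Phi_0|^2_{g_i}\leq\kappa^{-1}|d\Phi_0|^2_\beta$, the result has energy $\leq\eta$. This is a contradiction. QED.

\section{Enlarging Metrics and the Proof of the Trace Theorem}

Suppose that 1.B fails for a pair $(g_0,\beta)$. After multiplying $\beta$ by a constant slightly smaller than one,
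$$\lambda_0:=\lambda(g_0,\tr_{g_0}\beta)>0\quad\mbox{ and }\quad\sys(\beta)>\pi\sqrt{n-1}.$$
Choose $\kappa>0$ with $g_0\geq2\kappa\beta$, and put $\varepsilon=\lambda_0/(2A+2)$ with $A$ from 2.B.

A {\it state} is a triple $(g,V,a)$, where $g\geq g_0$ is a smooth metric, $0\leq a\leq A+1$, and $V$ is a smooth function such that $V\geq a|d\Phi|^2_g$ for some odd map $\Phi$ to a unit sphere. Its {\it value} is
$$\Theta=\lambda(g,\tr_g\beta+V)+\varepsilon a.$$
The state $(g_0,0,0)$ has the value $\lambda_0$. Inequality 2.B has two consequences.

$\bullet_1$ The values are bounded from above, since $\lambda(g,0)\leq A\sup|d\Phi_0|^2_{g_0}$ for $g\geq g_0$.

$\bullet_2$ If $\Theta\geq\lambda_0$, then $\lambda(g,\tr_g\beta+V)>0$, and hence $a<A$.

The following lemma contradicts $\bullet_1$ and thus proves 1.B.

\head{5.A. Improvement Lemma.} {\sl There is $c>0$ such that, for every state with value $\Theta\geq\lambda_0$, there is a state with value $\geq\Theta+c$.}

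\medskip
Theorem 4.C will provide a direction of increase at every metric. The difficulty is to follow such directions for a time which does not depend on the state. To this end we add a very small multiple of the Ricci flow, which keeps the metric regular at almost no cost.

\medskip
{\sc Preparation.} Let $(g_1,V_1,a_1)$ be the given state and let $p=n+3$. Constants $C$ depend only on $(X,g_0,\beta,\Phi_0)$, while constants $C_1$ may also depend on the state. We choose a small time $t_0\leq1$ {\it independently of the state}, and then a length $\ell$ which is small depending on $t_0$ and on the state.

Put $\bar g=\ell^{-2}g_1$. For small $\ell$ its balls of radius $100$ are as close to Euclidean ones as we wish, and
$$\ell^2\big(V_1+\tr_{g_1}\beta+|d\Phi_0|^2_{g_1}\big)\leq1.$$
Balls, the connection $\bar\nabla$ and unmarked norms of tensors refer to $\bar g$. For a metric $g$ write $\ell^{-2}g=\hat g=\bar g+k$ and $L=\hat g^{ij}\bar\nabla_i\bar\nabla_j$. Call $g$ {\it near} if $|k|+|\bar\nabla k|\leq\epsilon_n$ for a small dimensional constant $\epsilon_n$. Near metrics satisfy $\kappa\beta\leq\frac12g_1\leq g\leq2g_1$.

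Take a maximal $1$-separated set $\{x_j\}\subset X$. Let $\zeta_j=\zeta(dist(x_j,\cdot))$, where $\zeta$ is smooth and non-increasing, equals $1$ on $[0,10]$, equals $\exp(-1/(11-r))$ for $r$ slightly below $11$, and vanishes beyond. Near $r=11$ the second derivative of $\zeta$ dominates the first one. Therefore
$$L\zeta_j\geq-C_\ast\zeta_j$$
for all near metrics, where $C_\ast=C_\ast(n)$. Let
$$\mathcal B=\Big\{\sum y_j\zeta_j\ :\ 0\leq y_j\leq C_n\ell^{-2}\Big\},$$
with the dimensional constant $C_n$ specified in the proof of 5.B.

For a near metric $g$ and $B\in\mathcal B$, put
$$U=\tr_g\beta+V_1+B,$$
and let $m=u^2dvol_g=e^{-f}dvol_g$, where $u>0$ is the normalized minimizer for $\lambda(g,U)$. The scalar curvature of $\hat g$ is the sum of a bounded function and the divergence of a bounded vector field. Also $\ell^2U$ is bounded, and hence so is $\ell^2\lambda(g,U)$. By the Harnack inequality [GT2001, Theorem 8.20],
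$$\sup u\leq C\inf u\ \mbox{ on each ball of radius }11.\leqno{[Har]}$$
The same integration by parts defines $\lambda(g,U)$ and $u$ for near metrics of class $C^1$. The lowest eigenvalue remains simple, and $u\in H^1$ depends continuously on $(g,B)\in C^1\times\mathcal B$.

\medskip
{\it Controls.} A {\it control} is a triple $(h,B',\alpha)$, where $h$ is a smooth symmetric tensor with $0\leq h\leq g_1$, $B'\in\mathcal B$ and $\alpha\in\{0,1\}$, such that $B'\geq\alpha|d\Phi'|^2_{g_1}$ for some odd map $\Phi'$ to a unit sphere. Its {\it rate} at $(g,B)$ is
$$\mathbf r=\int\big(\la\beta-Ric_f,h\ra_g-B'\big)\,dm+\tfrac12\varepsilon\alpha.$$
One integration by parts removes the second derivatives of $g$ and $f$. So the rate of a fixed control is a continuous function of $(g,B)\in C^1\times\mathcal B$.

\head{5.B. Lemma.} {\sl There is $r_0>0$, independent of the state, of $t_0$ and of $\ell$, such that for every smooth near metric $g$ and every $B\in\mathcal B$ some control has rate $\geq2r_0$.}

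{\it Proof.} Let $\eta>0$ be small, and let $\delta$ be given by 4.C.

Suppose first that $\int W(g,m)\,dm>\delta$. On $\{W>0\}$ let $h=\frac12\xi\otimes\xi$, where $\xi$ is a measurable $g$-unit covector field dual to a lowest eigenvector of $Ric_f-\beta$, and let $h=0$ elsewhere. Then $0\leq h\leq g_1$ and $\int\la\beta-Ric_f,h\ra_g\,dm>\delta/2$. Approximate $h$ in $L^1$ by a smooth tensor with the same bounds. The control $(h,0,0)$ then has rate $\geq\delta/4$.

Otherwise, 4.C gives an odd map $\Phi$ to a unit sphere with $\int|d\Phi|^2_{g_1}dm\leq2\eta$. We smooth it at the scale $\ell$. Take a partition of unity $\{\varphi_j\}$ subordinate to the balls $B(x_j,2)$, with $\bar g$-gradients bounded in terms of $n$. Lift it to $\tilde X$, and let
$$\Phi^\circ=\sum\varphi_j\cdot\big(\mbox{the mean of }\Phi\mbox{ over }B(x_j,2)\big),$$
where the sum is over all lifted balls and the means refer to $dvol_{g_1}$. The map $\Phi^\circ$ is odd.

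Let $E_j$ be the mean of $|d\Phi|^2_{g_1}$ over $B(x_j,10)$. By the Poincar\'e inequality, applied to each component, the variance of $\Phi$ over this ball is at most a dimensional multiple of $\min(1,\ell^2E_j)$. Since $|\Phi|=1$, this variance controls both $\ell^2|d\Phi^\circ|^2_{g_1}$ and $(1-|\Phi^\circ|)^2$ on $B(x_j,1)$. Also $|d\Phi_0|^2_{g_1}\leq\ell^{-2}$. So the normalization $\Phi'$ of $\Phi^\circ$ given by 2.A(ii) satisfies
$$|d\Phi'|^2_{g_1}\leq B':=C_n\sum_j\min(\ell^{-2},E_j)\,\zeta_j.$$
This inequality specifies $C_n$, and $B'\in\mathcal B$. By $[Har]$ and the bounded overlap of the balls,
$$\int B'\,dm\leq C\int|d\Phi|^2_{g_1}dm\leq2C\eta.$$
Take $\eta=\varepsilon/8C$. Then the control $(0,B',1)$ has rate $\geq\varepsilon/4$. Thus $r_0=\frac18\min(\delta,\varepsilon)$ will do. QED.

\medskip
{\it Proof of} 5.A. {\it The flow.} For a control which is piecewise constant in time, consider the system
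$$\partial_tg=\ell^2\big(-2Ric(g)+\mathcal L_Zg\big)+h,\qquad\partial_tB=B'-C_\ast B,$$
with $g(0)=g_1$ and $B(0)=0$. Here $Z^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij})$ is the DeTurck vector field. Clearly $B(t)\in\mathcal B$ for $t\leq1$. By [Sh1989, Lemma 2.1], the first equation has the form
$$(\partial_t-L)k=O\big(|Rm(\bar g)|+|\bar\nabla k|^2\big)+\ell^{-2}h,\qquad0\leq\ell^{-2}h\leq\bar g.\leqno{[flow]}$$

As long as $g$ is near, $(\partial_t-\bar\Delta)k=O(\epsilon_n|\bar\nabla^2k|+1)$. For $t\leq t_0$, let $\mathcal N$ be the supremum over $x\in X$ of the parabolic $W^{2,1}_p$-norms of $k$ on $B(x,1)\times[0,t]$. The interior $L^p$-estimates for the heat operator with zero initial data [LSU1968, Chapter IV] give $\mathcal N\leq C(\epsilon_n\mathcal N+t_0^{1/p})$ with a dimensional $C$. Hence $\mathcal N\leq Ct_0^{1/p}$ if $\epsilon_n$ is small.

Extend $k$ by zero to negative times. Since $p>n+2$, the parabolic Sobolev embedding gives
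$$|k|+|\bar\nabla k|\leq Ct_0^{1/p},\leqno{[near]}$$
together with a H\"older bound on $k$ and $\bar\nabla k$ in space and time. For small $t_0$ the right hand side is $\leq\epsilon_n/2$, so $g$ stays near. By the Schauder estimates, the solution exists on all of $[0,t_0]$ and is smooth on each interval where the control is constant. The bounds on $\mathcal N$ and in $[near]$ do not depend on the control.

Take $\ell$ so small that $|Rm(\bar g)|\leq t_0^{2/p}$. Since $h\geq0$, the maximum principle for the lowest eigenvalue of $k$ in $[flow]$ gives
$$g(t_0)\geq(1-\vartheta)g_1,\qquad\vartheta=Ct_0^{1+2/p}.\leqno{[g\geq]}$$

{\it The derivative of $\lambda$.} By [Pe2002, \S1],
$$\frac d{dt}\lambda(g,U)=-\int\big(\la Ric_f,\partial_tg\ra_g+\partial_tU\big)\,dm.$$
The equation for the minimizer reads $Sc+2\Delta_gf-|\nabla f|_g^2=\lambda+U$, where $\Delta_g$ is the Riemannian Laplacian. So, by the weighted Bianchi identity, the divergence of $Ric_f$ with respect to $m$ is $\frac12dU$. Moreover,
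$$-2Ric+\mathcal L_Zg=-2Ric_f+\mathcal L_{Z+\nabla f}\,g,$$
$$\ell^2\int dU(Z+\nabla f)\,dm=\ell^2\int\big(dU(Z)+\Delta_gU\big)\,dm=\int LU\,dm.$$
Therefore
$$\frac d{dt}\lambda(g,U)=\int\Big(2\ell^2|Ric_f|_g^2-\la Ric_f,h\ra_g-(\partial_t-L)U\Big)\,dm.$$

We estimate $(\partial_t-L)U$ term by term. First, $(\partial_t-L)B\leq B'$, by the choice of $C_\ast$. Second, $|LV_1|\leq C_1\ell^2$. Third, the tensor $\ell^{-2}\beta$ has norm $\leq C$, because $g_1\geq g_0$, and its first two $\bar\nabla$-derivatives have norms $\leq C_1\ell$. So $[flow]$ and $[near]$ give
$$(\partial_t-L)\tr_g\beta\leq-\la\beta,h\ra_g+Ct_0^{2/p}+C_1\ell.$$
Altogether,
$$\frac d{dt}\lambda(g,U)+\tfrac12\varepsilon\alpha\geq\mathbf r-Ct_0^{2/p}-C_1\ell.\leqno{[rate]}$$

{\it The choice of the control.} Regard $t_0$ and $\ell$ as fixed. By the above bounds, all trajectories lie in one compact subset of $C^1\times\mathcal B$ and are equicontinuous in time. Since $\mathcal N$ is bounded, there is also a number $K$ such that every trajectory spends at least half of its time in the set
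$$\mathcal K=\big\{(g,B)\ :\ |k|+|\bar\nabla k|\leq\epsilon_n/2,\ \ \|k\|_{W^{2,p}(X)}\leq K\big\}.$$
This set is compact in $C^1\times\mathcal B$.

At each point of $\mathcal K$ some control has rate $>r_0$. Indeed, approximate $g$ in $W^{2,p}$ by smooth near metrics. The minimizers $u$ converge in $W^{2,p}$, so the tensors $Ric_f$ converge in $L^p$. As the controls are uniformly bounded, their rates converge {\it uniformly over all controls}, and 5.B applies.

By continuity and compactness, finitely many controls suffice for all of $\mathcal K$. Add to them the control $(0,0,0)$, whose rate is zero. Divide $[0,t_0]$ into short equal intervals. On each of them use the control from this finite list which has the largest rate at the beginning of the interval. By equicontinuity, if the intervals are short enough, the rate in use is always within $r_0/4$ of the largest rate in the list. Hence
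$$\int_0^{t_0}\mathbf r\,dt\geq\tfrac12r_0t_0-\tfrac14r_0t_0=\tfrac14r_0t_0.$$

{\it The new state.} Let $C_\ast t_0\leq\log2$, so that $B(t_0)\geq\frac12\int_0^{t_0}B'\,dt$. Put
$$a'=a_1+\tfrac12\int_0^{t_0}\alpha\,dt.$$
By $\bullet_2$ we have $a'\leq A+1$. By 2.A(i), $V_1+B(t_0)\geq a'|d\Phi|^2_{g_1}$ for some odd map $\Phi$ to a unit sphere. So $[g\geq]$ shows that
$$\Big((1-\vartheta)^{-1}g(t_0),\ \ (1-\vartheta)\big(V_1+B(t_0)\big),\ \ (1-\vartheta)a'\Big)$$
is a state. By scaling and $[rate]$, its value is at least
$$(1-\vartheta)\Big(\Theta+\tfrac14r_0t_0-Ct_0^{1+2/p}-C_1\ell\Big).$$
By $\bullet_1$ we have $\vartheta\Theta\leq Ct_0^{1+2/p}$. So if $t_0$ is small, independently of the state, and $\ell$ is then small enough, the new value is $\geq\Theta+\frac18r_0t_0$. QED.

\medskip
This completes the proof of 1.B and of the inequality $[Sc|sys]_n$.

\section{The Case of Equality}

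Let $X$ be projective-like, $Sc(g)\geq n(n-1)$ and $\sys(g)=\pi$. Let $g_t$ be the Ricci flow starting at $g$, for small $t\geq0$. The function $l(t)=\sys(g_t)$ is Lipschitz. We estimate its derivative as in the distance distortion bound of [Pe2002, \S8].

At a time where $l$ is differentiable, let $\gamma$ be a closed geodesic which realizes the systole. Then
$$l'=-\int_0^lRic(\dot\gamma,\dot\gamma)\,ds.$$
Every arc of length $l$ in a lift of $\gamma$ joins a point to its $\sigma$-image, hence is minimizing. The second variation formula gives, for all $a$,
$$\int_a^{a+l}\sin^2\Big(\frac{\pi(s-a)}l\Big)Ric(\dot\gamma,\dot\gamma)\,ds\leq\frac{(n-1)\pi^2}{2l}.$$
Averaging over $a$, we get $l'\geq-(n-1)\pi^2/l$. Thus
$$l(t)^2\geq\pi^2\big(1-2(n-1)t\big).$$

On the other hand, the equation $\partial_tSc=\Delta Sc+2|Ric|^2$ and the maximum principle give
$$Sc(g_t)\geq\frac{n(n-1)}{1-2(n-1)t}.$$
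By the strong maximum principle, this inequality is strict everywhere for $t>0$, unless $Ric(g)=(n-1)g$. Strict inequality would contradict $[Sc|sys]_n$ for a rescaling of $g_t$. So $Ric(g)=(n-1)g$.

The diameter of $\tilde X$ is at least $\sys(g)=\pi$. By Cheng's maximal diameter theorem [Ch1975], $\tilde X$ is the unit sphere. The involution $\sigma$ moves every point by $\pi$, so it is the antipodal map. This completes the proof of 1.A.

\section{References}

\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{2mm}

[ADS2015] L. Ambrosio, S. Di Marino, G. Savar\'e, {\sl On the duality between $p$-modulus and probability measures}, J. Eur. Math. Soc. 17 (2015).

[AES2016] L. Ambrosio, M. Erbar, G. Savar\'e, {\sl Optimal transport, Cheeger energies and contractivity of dynamic transport distances in extended spaces}, Nonlinear Anal. 137 (2016).

[AS1971] M. Atiyah, I. Singer, {\sl The index of elliptic operators IV}, Ann. of Math. 93 (1971).

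[AT2014] L. Ambrosio, D. Trevisan, {\sl Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).

[Ba2020] R. Bamler, {\sl Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

[BBEN2010] H. Bray, S. Brendle, M. Eichmair, A. Neves, {\sl Area-minimizing projective planes in 3-manifolds}, Comm. Pure Appl. Math. 63 (2010).

[BGL2014] D. Bakry, I. Gentil, M. Ledoux, {\sl Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

[Ch1975] S.-Y. Cheng, {\sl Eigenvalue comparison theorems and its geometric applications}, Math. Z. 143 (1975).

[CHZ2026] S. Cecchini, S. Hirsch, R. Zeidler, {\sl Stable 2-systoles, scalar curvature and spin$^c$ comass bounds}, arXiv:2604.25900.

[CW2026] T.-K. A. Chow, J. Wan, {\sl Small normal curvature and three-manifold topology}, arXiv:2608.18002.

[Gr1983] M. Gromov, {\sl Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

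[Gr2022] M. Gromov, {\sl Scalar curvature, injectivity radius and immersions with small second fundamental forms}, arXiv preprint, March 2022.

[GT2001] D. Gilbarg, N. Trudinger, {\sl Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

[KL2012] H. Koch, T. Lamm, {\sl Geometric flows with rough initial data}, Asian J. Math. 16 (2012).

[KS2026] D. Kazaras, P. Sweeney Jr., {\sl Volumes, areas, and lengths in $\mathbb S^1\times\mathbb{RP}^3$}, arXiv:2612.02864.

[Ku2015] K. Kuwada, {\sl Space-time Wasserstein controls and Bakry--Ledoux type gradient estimates}, Calc. Var. Partial Differential Equations 54 (2015).

[La2017] H. Lavenant, {\sl Time-convexity of the entropy in the multiphasic formulation of the incompressible Euler equation}, Calc. Var. Partial Differential Equations 56 (2017).

[Ll1998] M. Llarull, {\sl Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998).

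[LSU1968] O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, {\sl Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

[MWXYZ2026] Q. Ma, J. Wang, Z. Xie, G. Yu, B. Zhu, {\sl Positive scalar curvature and higher $\hat A$-genera}, arXiv:2612.11678.

[OA2026a] OpenAI, {\sl Positive scalar curvature forces rational inessentiality}, preprint, September 2026, \url{github.com/openai/math}.

[OA2026b] OpenAI, {\sl An integral scalar curvature bound for real simplicial volume}, preprint, October 2026, same repository.

[OA2026c] OpenAI, {\sl Spectral scalar curvature and uniform Urysohn width}, preprint, October 2026, same repository.

[Pe2002] G. Perelman, {\sl The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

[Pu1952] P. M. Pu, {\sl Some inequalities in certain nonorientable Riemannian manifolds}, Pacific J. Math. 2 (1952).

[Sh1989] W.-X. Shi, {\sl Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

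[Si2002] M. Simon, {\sl Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\endgroup

\end{document}
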